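# How many integer variables does a compact formulation need?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many integer variables are needed in polynomial-size mixed-integer formulations of several classical problems. Max-Cut needs $n-o(n)$ and quadratic assignment needs $\log_2 n!-o(n)$, so writing a solution in binary is asymptotically optimal. Linear ordering and clique partitioning need $\Theta(n\log n)$. Matching, and worst-case stable set and knapsack, need $\Theta(n)$. The last three results close gaps left by Cevallos, Weltge and Zenklusen and by Schade, Sinha and Weltge. All lower bounds allow unbounded integer variables, arbitrary real coefficients and any number of continuous variables.

## 1. Introduction

A variable is *implied integer* if its integrality constraint can be dropped without changing the mixed-integer hull. Van der Hulst and Walter [HW] develop the theory of this notion and study the problem of keeping as few integrality constraints as possible. They observe, for example, that $n$ binary variables make all $\binom n2$ product variables of Fortet's linearization implied integer. Affine TU decompositions [BHWZ] and the integrality number [PSW] pursue the same goal by reformulation. We ask how far any such method can go.

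Let $P\subseteq\mathbb R^D$ be a polytope with vertex set $X$. A **formulation of $P$ with $k$ integer variables** consists of a convex set $Q\subseteq\mathbb R^p$ and affine maps $\pi:\mathbb R^p\to\mathbb R^D$ and $\sigma:\mathbb R^p\to\mathbb R^k$ such that
$$P=\operatorname{conv}\{\pi(u):u\in Q,\ \sigma(u)\in\mathbb Z^k\}.$$
It is **linear of size $m$** if $Q$ is given by $m$ linear inequalities, and **semidefinite of size $m$** if $Q$ is given by an $m\times m$ linear matrix inequality. Linear equations are free in both cases.

The linear model is that of [HWZ, CWZ, SSW]. It covers any combination of auxiliary variables, cutting planes and implied-integer detection that does not depend on the objective. The least size of a linear formulation with $k=0$ is the extension complexity $\operatorname{xc}(P)$.

### Previous results

Hildebrand, Weismantel and Zenklusen [HWZ] proved $k=\Omega(\sqrt{n/\log n})$ for polynomial-size linear formulations of the matching and traveling salesman (TSP) polytopes of $K_n$. Cevallos, Weltge and Zenklusen [CWZ] proved $k=\Omega(n/\log n)$ for the matching, cut and TSP polytopes, for sizes up to $2^{cn}$. Schade, Sinha and Weltge [SSW] proved $k=\Omega(n/\log^2n)$ for certain stable set and knapsack polytopes, for sizes up to $2^{cn/\log n}$. These are the best bounds we know of.

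The last two papers convert a formulation into an $\varepsilon$-approximate linear program of size $m(1+k/\varepsilon)^{O(k)}$, which loses a logarithmic factor in $k$.

If the projected feasible set must equal $X$, the midpoint lemma of [LVZ] gives $k\ge\log_2|X|$. This does not apply to optimization, where only the convex hull matters. The assignment problem, for instance, has $n!$ solutions and needs no integer variables.

### New results

For linear formulations of polynomial size we obtain the following bounds.

| Polytope | Previous lower bound | New lower bound | Upper bound |
|---|---|---|---|
| Cut | $\Omega(n/\log n)$ | $n-O(n^{3/4}\log^2n)$ | $n-1$ |
| Quadratic assignment | – | $\log_2n!-O(n^{3/4}\log^2n)$ | $\lceil\log_2n!\rceil$ |
| Linear ordering, clique partitioning | – | $\Omega(n\log n)$ | $O(n\log n)$ |
| Stable set, knapsack (worst case) | $\Omega(n/\log^2n)$ | $\Omega(n)$ | $n$ |
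| Matching | $\Omega(n/\log n)$ | $\Omega(n)$ | $n$ [CWZ] |
| TSP | $\Omega(n/\log n)$ | $\Omega(n)$ | $O(n\log n)$ [CWZ] |

A dash means that we know of no bound beyond those inherited from the cut polytope. In all statements $n$ is sufficiently large.

**Theorem 1.** Let $P$ be the cut polytope of $K_n$ or the quadratic assignment polytope of order $n$, with vertex set $X$. Every linear formulation of $P$ of size $m\ge n$ has
$$k\ \ge\ \log_2|X|-O\big((n\log m)^{3/4}(\log n)^{5/4}\big).$$
Conversely, $P$ has a polynomial-size linear formulation with $\lceil\log_2|X|\rceil$ binary variables.

The Boolean quadric polytope on $n$ variables is affinely isomorphic to the cut polytope of $K_{n+1}$ [DS]. So no polynomial-size linear reformulation can remove a constant fraction of the $n$ integrality constraints in Fortet's model.

**Theorem 2.** Every linear formulation of size at most $2^{n^{1/20}}$ of the linear ordering polytope or the clique partitioning polytope on $n$ elements has $k=\Omega(n\log n)$. Both polytopes have polynomial-size linear formulations with $O(n\log n)$ binary variables.

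These two polytopes have extension complexity $2^{O(n)}$, by dynamic programming over subsets. Thus the number of integer variables needed can be of larger order than $\log\operatorname{xc}(P)$, which the method of [CWZ, SSW] cannot detect.

**Theorem 3.** There is a constant $c>0$ such that every linear or semidefinite formulation of each of the following polytopes has $k+\log_2m\ge cn$:

- the stable set polytope of a suitable graph with $n$ vertices and $O(n)$ edges;
- a suitable knapsack polytope with $n$ items;
- the cut polytope and the TSP polytope of $K_n$.

**Theorem 4.** There is a constant $c>0$ such that, for every integer $d\ge1$ and all $n\ge n_0(d)$, every linear formulation of the matching polytope of $K_n$ of size at most $n^d$ has $k\ge cn/\log(d+1)$.

The proofs use two new ways to eliminate general integer variables. The first (Proposition 6) keeps a $2^{-k}$ fraction of the solutions, as fixing $k$ binary variables would, and controls the resulting linear program on random objectives. It gives Theorems 1 and 2. The second (Proposition 9) controls all objectives and replaces the loss $(1+k/\varepsilon)^{O(k)}$ by $(1/\varepsilon)^{O(k)}$. It gives Theorems 3 and 4.

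## 2. Preliminaries

We may assume $k,m\ge1$. A formulation of $P$ gives formulations with the same $m$ and $k$ for all faces of $P$ (add an equation) and for all affine images of $P$.

Each $x\in X$ is an extreme point of $P$, so it has a lift $u_x\in Q$ with $\pi(u_x)=x$ and $z_x:=\sigma(u_x)\in\mathbb Z^k$. We fix these lifts. For $t\in\mathbb Z^k$, the **fiber**
$$F_t=\{\pi(u):u\in Q,\ \sigma(u)=t\}$$
is contained in $P$, and it has a description of size $m$ without integer variables.

We use lattice centerpoints, as studied by Basu and Oertel [BO].

**Lemma 5.** Let $\nu$ be a finitely supported probability measure on a translate $\Lambda$ of a full-rank lattice in $\mathbb R^k$. There is a point $t\in\Lambda$ such that every convex set missing $t$ has measure at most $1-2^{-k}$.

*Proof.* Doignon's theorem [Do] says that finitely many convex sets have a common point in $\Lambda$ if every $2^k$ or fewer of them do. Consider the convex hulls of all subsets of the support that have measure greater than $1-2^{-k}$. By the union bound, any $2^k$ of them share a support point. Take $t\in\Lambda$ in all of them. ∎

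**The upper bounds in Theorems 1 and 2.** Suppose a polynomial-size Boolean circuit maps $\{0,1\}^k$ onto $X\subseteq\{0,1\}^D$. Give each gate a continuous variable in $[0,1]$. Describe negations by equations, and each conjunction $g=a\wedge b$ by
$$g\le a,\qquad g\le b,\qquad g\ge a+b-1.$$
Integrality of the $k$ inputs forces every gate to its correct value. Cuts can be decoded from $n-1$ bits, permutations from $\lceil\log_2n!\rceil$ bits, and partitions from $n\lceil\log_2n\rceil$ bits. This gives the stated upper bounds.

## 3. The sharp bounds

For a nonempty compact set $A$, put $h_A(g)=\max_{x\in A}\langle g,x\rangle$. Its **Gaussian width** is $w(A)=\mathbb E\,h_A(g)$, where $g$ is a standard Gaussian vector. Orthogonal projections do not increase $w$.

If $A$ lies in the ball of radius $\rho$ about the origin, then $h_A$ is $\rho$-Lipschitz, and Gaussian concentration gives
$$\mathbb E\,e^{\lambda h_A(g)}\le e^{\lambda w(A)+\lambda^2\rho^2/2}\qquad(\lambda>0).\tag{1}$$
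If $A$ is also finite, then $w(\operatorname{conv}A)\le\rho\sqrt{2\ln|A|}$.

### 3.1 Replacing integrality by one inequality

**Proposition 6.** Let $X\subseteq\{0,1\}^D$ consist of vectors with at most $\rho^2$ ones. Suppose $P=\operatorname{conv}X$ has a linear formulation of size $m$ with $k$ integer variables. For every probability measure $\mu$ on $X$ there is a polytope $A\subseteq[0,1]^D$ with
$$\operatorname{xc}(A)\le m+2D+2k+2,\qquad \mu(A\cap X)\ge2^{-k},\qquad w(A)\le3w(P)+3+5\rho\sqrt k.$$

*Proof.* Let $R$ be the set of pairs $(x,s)=(\pi(u),\sigma(u))$, $u\in Q$, such that $0\le x\le1$, $\sum_ix_i\le\rho^2$, and $s$ lies in a fixed box containing all $z_x$. Then $R$ is a polytope.

Let $K$ be its projection to $\mathbb R^k$, and put $R_s=\{x:(x,s)\in R\}$. Each $R_s$ lies in the ball of radius $\rho$. If $s$ is integral, then $R_s\subseteq P$.

The function $\varphi(s)=w(R_s)$ is concave on $K$, because
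$$R_{\theta s+(1-\theta)s'}\supseteq\theta R_s+(1-\theta)R_{s'}\qquad(0\le\theta\le1).$$
It is upper semicontinuous, by compactness of $R$ and Fatou's lemma. Hence
$$U=\{s\in K:\varphi(s)\ge w(P)+1\}$$
is compact and convex, and it contains no integer point.

Apply Lemma 5 to the law of $z_x$ under $\mu$, obtaining $t\in\mathbb Z^k$. If $U\neq\emptyset$, choose an open halfspace that contains $U$ and misses $t$, and let $H$ be its complement. Otherwise put $H=\mathbb R^k$. In both cases $\mu\{x:z_x\in H\}\ge2^{-k}$. Put
$$K'=K\cap H,\qquad A=\bigcup_{s\in K'}R_s.$$
Then $A$ is a projection of $R\cap(\mathbb R^D\times H)$, so it has the first two required properties. Moreover, $w(R_s)\le w(P)+1$ for all $s\in K'$.

It remains to bound $w(A)$. Fix $g$, and choose $(x^*,s^*)\in R$ with $s^*\in K'$ and $\langle g,x^*\rangle=h_A(g)$. If $s\in\frac23s^*+\frac13K'$, then $R_s$ contains $\frac23x^*+\frac13x'$ for some $x'\in A$. Therefore
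$$h_{R_s}(g)\ge\tfrac23h_A(g)-\tfrac13h_A(-g).$$
A uniformly random point $S$ of $K'$ lies in $\frac23s^*+\frac13K'$ with probability $3^{-\dim K'}\ge3^{-k}$. So for every $g$ and every $\lambda>0$,
$$3^{-k}\exp\big(\lambda(\tfrac23h_A(g)-\tfrac13h_A(-g))\big)\le\mathbb E_S\exp(\lambda h_{R_S}(g)).$$
Take expectations over $g$, using Jensen's inequality on the left and (1) on the right. This gives
$$\frac{w(A)}3\le w(P)+1+\frac{\lambda\rho^2}2+\frac{k\ln3}{\lambda}.$$
Choose $\lambda=\sqrt{2k\ln3}/\rho$, and note that $3\sqrt{2\ln3}<5$. ∎

### 3.2 Small linear programs are wide

The next lemma combines Yannakakis' factorization [Ya] with hypercontractivity. Fawzi [Fa] uses a similar combination for the positive semidefinite cone. For $y\in\{\pm1\}^N$, write $\chi(y)=(y_iy_j)_{i<j}$.

**Lemma 7.** Let $N\ge2$ and $M\ge1$. Let $A'\subseteq[-1,1]^{\binom N2}$ be a polytope with $\operatorname{xc}(A')\le M$, and put $L=\ln(MN^4)$. For any points $v(y)\in A'$ indexed by $y\in\{\pm1\}^N$,
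$$\mathbb E_y\langle v(y),\chi(y)\rangle\le1+10L^{3/2}w(A').$$

*Proof.* We first recall a standard estimate. Let $f\ge0$ be a function on a discrete cube with $\mathbb Ef=1$ and $\max f\le e^L$. Since $L\ge2$, Bonami's inequality [OD] gives $\|p\|_L\le L^{d/2}\|p\|_2$ for polynomials $p$ of degree $d$. By Hölder's inequality,
$$\mathbb E[fp]\le(\max f)^{1/L}\|p\|_L\le eL^{d/2}\|p\|_2.$$
So the vector of degree-$d$ Fourier coefficients of $f$ has norm at most $eL^{d/2}$.

Now let $g$ be uniform in $\{\pm1\}^{\binom N2}$ and independent of $y$. By linear programming duality, there are nonnegative functions $\alpha_j,\beta_j$ with
$$h_{A'}(g)-\langle g,v(y)\rangle=\sum_{j=1}^M\alpha_j(g)\beta_j(y).\tag{2}$$
Here $\alpha_j(g)$ is a dual multiplier and $\beta_j(y)$ is a slack of a lift of $v(y)$.

Put $p_j=\mathbb E\alpha_j\cdot\mathbb E\beta_j$. Taking expectations in (2) gives
$$\sum_jp_j=\mathbb E\,h_{A'}(g)\le\sqrt{\pi/2}\;w(A').$$
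The inequality is Jensen's, applied to the absolute values of the Gaussian coordinates.

Next multiply (2) by $\langle g,\chi(y)\rangle$ and take expectations. Since $\mathbb E\chi(y)=0$, we get
$$\mathbb E\langle v(y),\chi(y)\rangle=-\sum_j\big\langle\mathbb E[\alpha_j(g)g],\ \mathbb E[\beta_j(y)\chi(y)]\big\rangle.$$
The $j$th term has absolute value at most $N^2p_j$. So the terms with $p_j<1/(MN^2)$ contribute at most $1$ in total.

Consider any other term. By (2), $\max\alpha_j\cdot\max\beta_j\le N^2$. Hence both $\alpha_j/\mathbb E\alpha_j$ and $\beta_j/\mathbb E\beta_j$ are bounded by $N^2/p_j\le e^L$. The Fourier estimate with $d=1$ and $d=2$ bounds the term by $e^2L^{3/2}p_j$. Summing over $j$ and using $e^2\sqrt{\pi/2}<10$ proves the lemma. ∎

### 3.3 Proofs of Theorems 1 and 2

A set $\Omega'\subseteq[b]^n$ **shatters** $I\subseteq[n]$ if there are labels $a_i^-<a_i^+$ for $i\in I$ with the following property: for every $y\in\{\pm1\}^I$, some $c\in\Omega'$ has $c_i=a_i^{y_i}$ for all $i\in I$. Natarajan's lemma [Na] states that if no set of more than $N$ coordinates is shattered, then $|\Omega'|\le(nb^2)^N$.

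For each of the four polytopes, we map a set of words $\Omega\subseteq[b]^n$ to vertices $x(c)$ as follows.

| Polytope | $\Omega$ | Coordinates of $x(c)$ |
|---|---|---|
| Cut | $[2]^n$ | $x_{ij}=\mathbf 1[c_i\ne c_j]$ for $i<j$ |
| Quadratic assignment | permutations in $[n]^n$ | $x_{ia,ja'}=\mathbf 1[c_i=a,\ c_j=a']$ |
| Clique partitioning | $[b]^n$ | $x_{ij}=\mathbf 1[c_i=c_j]$ for $i<j$ |
| Linear ordering | $[b]^n$ | $x_{ij}=\mathbf 1[c_i\le c_j]$ for $i<j$ |

In the last two rows, $b=n$ gives all vertices and defines the polytope. For the proof we take $b=\lfloor n^{1/10}\rfloor$.

We may assume $k\le\log_2|\Omega|\le n\log_2n$. In each case the polytope has at most $n^n$ vertices, each with at most $n^2$ ones. Apply Proposition 6 with $\rho=n$, and with $\mu$ the law of $x(c)$ for uniform $c\in\Omega$. We obtain a polytope $A$ with
$$\operatorname{xc}(A)\le m+O(n^4),\qquad w(A)=O(n^{3/2}\sqrt{\log n}).$$
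The set $\Omega'=\{c\in\Omega:x(c)\in A\}$ has at least $2^{-k}|\Omega|$ elements. So it shatters a set $I$ with
$$|I|\ge\frac{\log_2|\Omega|-k}{\log_2(nb^2)}.\tag{3}$$

For cut and quadratic assignment, put $J=I$. In the other two cases, choose $J\subseteq I$ with $|J|\ge|I|/b^2$ on which the pair $(a_i^-,a_i^+)$ is constant.

Define a linear map $x\mapsto(v_{ij})$, indexed by pairs $i<j$ in $J$. We list its value at a word realizing the pattern $y\in\{\pm1\}^J$.

- Cut: $v_{ij}=-x_{ij}$, with value $(y_iy_j-1)/2$.
- Quadratic assignment: $v_{ij}=\frac12\sum_{\theta,\theta'\in\{\pm1\}}\theta\theta'\,x_{ia_i^\theta,\,ja_j^{\theta'}}$, with value $y_iy_j/2$.
- Clique partitioning: $v_{ij}=x_{ij}$, with value $(1+y_iy_j)/2$.
- Linear ordering: $v_{ij}=x_{ij}$, with value $1-(1+y_i)(1-y_j)/4$.

In every case the map has orthonormal rows and sends $[0,1]^D$ into $[-1,1]^{\binom{|J|}2}$. Also $\mathbb E_y[v_{ij}y_iy_j]\ge1/4$. If $|J|\ge2$, Lemma 7 applied to the image of $A$ gives
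$$\tfrac14\tbinom{|J|}2=O\big((n\log(mn))^{3/2}\sqrt{\log n}\big).$$
Hence
$$|J|=O\big((n\log(mn))^{3/4}(\log n)^{1/4}\big).\tag{4}$$

For cut and quadratic assignment, (3) and (4) prove Theorem 1.

For the other two polytopes, suppose $k\le\frac12n\log_2b$. Then (3) gives $|I|=\Omega(n)$, so $|J|=\Omega(n^{4/5})$. For $m\le2^{n^{1/20}}$, however, (4) gives $|J|=O(n^{63/80}(\log n)^{1/4})$. This is a contradiction. So $k>\frac12n\log_2b$, which proves Theorem 2. ∎

## 4. One fiber approximates many solutions

We first show that a polytope has, at each of its points, a cap that is covered by few translates of the Macbeath region at that point. The volume estimate is a weighted version of an inequality of Milman and Pajor [MP].

**Lemma 8.** Let $K\subseteq\mathbb R^k$ be a polytope, let $u\in K$, and let $q\ge2$. There is a set $C$ with $u\in C\subseteq K$ such that:

1. $K\setminus C$ is convex;
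2. every finite set $Z\subseteq C$ contains a subset $Z_0$ of size at most $(4q)^k$ such that each $z\in Z$ has some $z_0\in Z_0$ with $u+(q-1)(z_0-z)\in K$.

*Proof.* Translate so that $u=0$. Let $K_0$ be the face of $K$ with $0$ in its relative interior, and let $d=\dim K_0$. If $d=0$, take $C=\{0\}$. Otherwise work in the span of $K_0$.

The function $c\mapsto\int_{K_0}e^{\langle c,s\rangle}ds$ tends to infinity as $\|c\|\to\infty$. Let $c$ minimize it, and let $V$ be the minimum. The gradient vanishes at $c$, so the probability density $f(s)=e^{\langle c,s\rangle}/V$ on $K_0$ has mean zero. Put
$$C=\{s\in K_0:\langle c,s\rangle\ge0\},\qquad M=K_0\cap(-K_0).$$
If a point of $C$ lies strictly between two points of $K$, then both lie in the face $K_0$, and at least one of them lies in $C$. This proves property 1.

We claim that
$$\operatorname{vol}M\ge2^{-d}V.\tag{5}$$
Let $\psi(s)=\operatorname{vol}\{v:s+v\in K_0,\ s-v\in K_0\}$. This function is log-concave by the Brunn–Minkowski inequality, and $\psi(0)=\operatorname{vol}M$. The midpoint $T$ of two independent samples from $f$ has mean zero and density
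$$p(s)=2^de^{2\langle c,s\rangle}\psi(s)/V^2.$$
Nonnegativity of relative entropy, followed by Jensen's inequality, gives
$$0\le\mathbb E\ln\frac{p(T)}{f(T)}=d\ln2+\mathbb E\ln\psi(T)-\ln V\le d\ln2+\ln\psi(0)-\ln V.$$
This is (5).

Put $\eta=1/(2q-2)$. Choose a maximal subset $Z_0\subseteq Z$ for which the sets $z_0+\eta M$ are pairwise disjoint. By maximality, every $z\in Z$ satisfies $z_0-z\in2\eta M$ for some $z_0\in Z_0$. Then $(q-1)(z_0-z)\in M\subseteq K$.

The sets $(z_0+\eta M)/(1+\eta)$ are disjoint subsets of $K_0$. Each is symmetric about a point where $\langle c,s\rangle\ge0$. So the integral of $e^{\langle c,s\rangle}$ over each of them is at least its volume, which is $(2q-1)^{-d}\operatorname{vol}M$. These integrals sum to at most $V$. By (5), $|Z_0|\le(4q-2)^d\le(4q)^k$. ∎

**Proposition 9.** Consider any formulation of $P$ with $k$ integer variables. Let $\mu$ be a probability measure on $X$, and let $q\ge2$ be an integer. There are $t\in\mathbb Z^k$ and $Y\subseteq X$ with $\mu(Y)\ge(8q^2)^{-k}$ such that, for every $x\in Y$,
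$$\Big(1-\frac1q\Big)x+\frac1q\,x'\in F_t\quad\text{for some }x'\in P.$$

*Proof.* Let $K=\operatorname{conv}\{z_x:x\in X\}$. Some coset $\Lambda$ of $q\mathbb Z^k$ contains $z_x$ with probability at least $q^{-k}$. Let $\nu$ be the law of $z_x$ conditioned on lying in $\Lambda$. Lemma 5 gives a point $u\in\Lambda$, and $u\in K$ because $\nu(K)=1$.

Take $C$ from Lemma 8. The convex set $K\setminus C$ misses $u$, so $\nu(C)\ge2^{-k}$. Apply property 2 to the support points of $\nu$ in $C$. By averaging, there are $z_0\in\Lambda$ and $Y\subseteq X$ with
$$\mu(Y)\ge q^{-k}2^{-k}(4q)^{-k}=(8q^2)^{-k}$$
such that $s_x:=u+(q-1)(z_0-z_x)\in K$ for all $x\in Y$.

Put $t=z_0+(u-z_0)/q$. This point is integral because $u,z_0\in\Lambda$. For $x\in Y$, choose a convex combination $u'$ of the fixed lifts with $\sigma(u')=s_x$. Then $x'=\pi(u')$ lies in $P$. The point $(1-1/q)u_x+u'/q$ lies in $Q$, and its image under $\sigma$ is $t$. ∎

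The **psd rank** of a nonnegative matrix $(M_{ab})$ is the least $r$ for which $M_{ab}=\operatorname{Tr}(U_aV_b)$ with positive semidefinite (psd) $r\times r$ matrices $U_a,V_b$. It is subadditive under sums and under concatenation of columns.

We use the standard factorization theorem [GPT, FMPTW]. If a set $F$ has a semidefinite description of size $m$ without integer variables, then evaluating affine functions that are nonnegative on $F$ at points of $F$ gives a matrix of psd rank at most $m+1$.

**Corollary 10.** Let $X\subseteq\{0,1\}^D$, and suppose $\operatorname{conv}X$ has a semidefinite formulation of size $m$ with $k$ integer variables. Let $\langle c_a,x\rangle\le b_a$ be finitely many valid inequalities with $c_a\ge0$. For every integer $q\ge2$, the matrix
$$\big(b_a-(1-1/q)\langle c_a,x\rangle\big)_{a,\ x\in X}$$
has psd rank at most $D(m+2)(8q^2)^k$.

*Proof.* Apply Proposition 9 repeatedly, each time with $\mu$ uniform on the points not yet covered. After $J=D(8q^2)^k$ rounds, at most $2^De^{-D}<1$ points remain. So each $x\in X$ has a point $p_x=(1-1/q)x+x'/q$ in one of $J$ fibers. The matrix entry equals
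$$(b_a-\langle c_a,p_x\rangle)+\langle c_a,x'\rangle/q.$$
The first summand has psd rank at most $J(m+1)$. The second has psd rank at most $D$, since $c_a,x'\ge0$. ∎

## 5. Stable set, knapsack and TSP

To use Corollary 10 with constant $q$, we need a polytope defined by a linear number of small constraints that is exponentially hard to approximate within a constant factor. We obtain one from a lifting lemma in the style of Lee, Raghavendra and Steurer [LRS], with a gadget of constant size.

Exponential semidefinite lower bounds for constraint satisfaction are the subject of the recent preprint [Exp], whose text we have not been able to consult. It may contain an equivalent lemma. We therefore give a complete proof, but claim no priority for Lemma 11, its method, or the case $k=0$ of Theorem 3.

Write $y^S=\prod_{i\in S}y_i$. For $a\in[B]^N$ and $\xi\in\{\pm1\}^{N\times B}$, write $\xi[a]=(\xi_{1,a_1},\dots,\xi_{N,a_N})$, and let $\xi_i$ denote the $i$th row of $\xi$.

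**Lemma 11.** Let $0<\alpha\le1$, $\lambda=16^{1/\alpha}$ and $B=\lceil\lambda^4\rceil$. Let $f:\{\pm1\}^N\to[0,1]$. Suppose a linear functional $\tilde{\mathbb E}$ on the functions on $\{\pm1\}^N$ satisfies
$$|\tilde{\mathbb E}y^S|\le1\ \text{ for all }S,\qquad\tilde{\mathbb E}p^2\ge0\ \text{ if }\deg p\le\alpha N,\qquad\tilde{\mathbb E}f\le-\tfrac1{12}.$$
Then the matrix $(f(\xi[a]))_{a,\xi}$ has psd rank at least $2^N/108$.

*Proof.* Throughout, $\|\cdot\|$ is the Frobenius norm, and $a$ and $\xi$ are uniform and independent.

Suppose $f(\xi[a])=\operatorname{Tr}(U_aV_\xi)$ with psd $r\times r$ matrices. After restricting to the range of $\mathbb E_aU_a$ and changing basis, we may assume $\mathbb E_aU_a=I$. Then $\|V_\xi\|\le\operatorname{Tr}V_\xi\le1$ and $\mathbb E_a\operatorname{Tr}U_a=r$.

*Step 1: one bit.* Put $\ell(y)=(1,y/\lambda)^{\mathsf T}$. Given psd matrices $G_+$ and $G_-$, we construct a psd matrix $G'$ of twice their order such that
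$$(\ell(y)\otimes I)^{\mathsf T}G'(\ell(y)\otimes I)=G_y\quad\text{for }y=\pm1,\tag{6}$$
$$\|G'\|\le\tfrac12\|G_++G_-\|+\tfrac{\lambda^2}4\|G_+-G_-\|.\tag{7}$$

Let $\Sigma=\sqrt{G_+}+\sqrt{G_-}$ and $\Delta=\sqrt{G_+}-\sqrt{G_-}$. Put
$$W=\frac12\begin{pmatrix}\Sigma\\ \lambda\Delta\end{pmatrix},\qquad G'=WW^{\mathsf T}.$$
Then $(\ell(y)\otimes I)^{\mathsf T}W=\sqrt{G_y}$, which gives (6). Also
$$\|G'\|=\|W^{\mathsf T}W\|=\big\|\tfrac12(G_++G_-)+\tfrac{\lambda^2-1}4\Delta^2\big\|.$$
So (7) follows from the Powers–Størmer-type inequality $\|\Delta^2\|\le\|G_+-G_-\|$, which we now verify.

Choose an orthonormal basis in which $\Delta$ is diagonal. Since $G_+-G_-=(\Delta\Sigma+\Sigma\Delta)/2$, its diagonal entries are $\Delta_{ii}\Sigma_{ii}$. Since $\Sigma\pm\Delta\succeq0$, we have $\Sigma_{ii}\ge|\Delta_{ii}|$. Hence $\|G_+-G_-\|^2\ge\sum_i\Delta_{ii}^4=\|\Delta^2\|^2$.

*Step 2: all bits.* We define psd matrices $G_i$ of order $2^ir$ that depend only on $a_1,\dots,a_i$ and $\xi_{i+1},\dots,\xi_N$. Start with $G_0=V_\xi$. Obtain $G_i$ by applying Step 1 to
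$$G_\pm=\mathbb E_{\xi_i}[\,G_{i-1}\mid\xi_{i,a_i}=\pm1\,].$$
Here
$$\tfrac12(G_++G_-)=\mathbb E_{\xi_i}G_{i-1},\qquad\tfrac12(G_+-G_-)=\mathbb E_{\xi_i}[\xi_{i,a_i}G_{i-1}].$$
The matrix $G_{i-1}$ does not depend on $a_i$. So Bessel's inequality gives
$$\mathbb E_{a_i}\big\|\mathbb E_{\xi_i}[\xi_{i,a_i}G_{i-1}]\big\|^2\le\frac1B\,\mathbb E_{\xi_i}\|G_{i-1}\|^2.$$
By (7) and the triangle inequality in $L^2$,
$$(\mathbb E\|G_i\|^2)^{1/2}\le\Big(1+\frac{\lambda^2}{2\sqrt B}\Big)(\mathbb E\|G_{i-1}\|^2)^{1/2}\le2\,(\mathbb E\|G_{i-1}\|^2)^{1/2}.$$
Hence $\mathbb E_a\|G_N\|\le2^N$. By Markov's inequality, we can fix $a$ with $\|G_N\|\le3\cdot2^N$ and $\operatorname{Tr}U_a\le3r$.

*Step 3: truncation.* Split $G_N$ into $r\times r$ blocks $G_{S,T}$, indexed by $S,T\subseteq[N]$. Applying (6) once for each bit gives
$$\mathbb E[V_\xi\mid\xi[a]=y]=\sum_{S,T}\lambda^{-|S|-|T|}y^Sy^T\,G_{S,T}.$$
Put $\Gamma_{S,T}=\operatorname{Tr}(U_aG_{S,T})$. The matrix $\Gamma$ is psd, its entries have absolute value at most $9r\,2^N$, and
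$$f(y)=\sum_{S,T}\lambda^{-|S|-|T|}\,\Gamma_{S,T}\,y^Sy^T.$$

The terms with $|S|,|T|\le\alpha N$ come from a principal submatrix of $\Gamma$. They form a sum of squares of polynomials of degree at most $\alpha N$, so $\tilde{\mathbb E}$ is nonnegative on their sum.

There are at most $4^N$ other terms, and each has $\lambda^{-|S|-|T|}\le16^{-N}$. Therefore
$$-\tfrac1{12}\ge\tilde{\mathbb E}f\ge-4^N\cdot16^{-N}\cdot9r\,2^N=-9r\,2^{-N}.$$
This gives $r\ge2^N/108$. ∎

### Proof of Theorem 3

We use the following theorem of Grigoriev [Gr] and Schoenebeck [Sc]. There is a constant $\alpha>0$ such that, for all large $N$, there is a system $\mathcal E$ of $O(N)$ equations $y_iy_jy_l=\pm1$ on $y\in\{\pm1\}^N$ with two properties.

- The fraction $\operatorname{val}(y)$ of satisfied equations is at most $2/3$ for every $y$.
- A linear functional $\tilde{\mathbb E}$ on the functions of degree at most $2\lfloor\alpha N\rfloor$ satisfies $\tilde{\mathbb E}1=\tilde{\mathbb E}\operatorname{val}=1$, and $\tilde{\mathbb E}p^2\ge0$ whenever $\deg p\le\alpha N$.

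Applying the last condition to $p=y^S\pm y^T$ shows that all moments of $\tilde{\mathbb E}$ lie in $[-1,1]$. Extend $\tilde{\mathbb E}$ by setting the higher moments to zero. Lemma 11 then applies to $f=\frac23-\frac34\operatorname{val}$. Let $B$ be the constant from that lemma.

*A hard set-partitioning polytope.* To each $\xi\in\{\pm1\}^{N\times B}$ associate a 0/1 vector $x(\xi)$ with two kinds of coordinates.

- For $i\in[N]$, $s\in[B]$ and $\theta=\pm1$, the coordinate $x_{i,s}^\theta$ indicates that $\xi_{i,s}=\theta$.
- For an equation $e$ on variables $i_1,i_2,i_3$, a triple $\mathbf s\in[B]^3$ and a pattern $\beta\in\{\pm1\}^3$, the coordinate $x_{e,\mathbf s}^\beta$ indicates that $\xi_{i_j,s_j}=\beta_j$ for $j=1,2,3$.

The vectors $x(\xi)$ are exactly the 0/1 solutions of
$$x_{i,s}^++x_{i,s}^-=1,\qquad x_{i_j,s_j}^{-\theta}+\sum_{\beta:\,\beta_j=\theta}x_{e,\mathbf s}^\beta=1,$$
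taken over all indices. Write this system as $Ax=\mathbf1$. The 0/1 matrix $A$ has $O(N)$ rows, $D=O(N)$ columns and at most five ones per row. Let $P_0$ be the convex hull of its 0/1 solutions.

For $a\in[B]^N$, let $c_a$ give weight $1/|\mathcal E|$ to each coordinate $x_{e,\mathbf s}^\beta$ for which $\mathbf s=(a_{i_1},a_{i_2},a_{i_3})$ and $\beta$ satisfies $e$. All other weights are zero. Then
$$\langle c_a,x(\xi)\rangle=\operatorname{val}(\xi[a])\le\tfrac23.$$
With $q=4$ and $b_a=2/3$, the matrix in Corollary 10 is $(f(\xi[a]))$. So every semidefinite formulation of $P_0$ satisfies
$$D(m+2)\,128^k\ge2^N/108,$$
and hence $k+\log_2m=\Omega(N)$. Linear formulations are the diagonal special case.

*Reductions.* It remains to obtain $P_0$ as a projection of a face of each listed polytope, with $n=O(N)$.

- **Stable set.** Join two columns of $A$ if they have a one in the same row. This graph has $O(N)$ vertices and edges. The rows give valid clique inequalities, and making all of them tight yields $P_0$.
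- **Knapsack.** Give item $j$ weight $\sum_i6^iA_{ij}$, and use capacity $\sum_i6^i$. For 0/1 vectors we have $(Ax)_i\le5$, so the capacity constraint is tight exactly when $Ax=\mathbf1$.
- **Cut.** The stable set polytope of a graph is a projection of the face of the Boolean quadric polytope on which $x_ix_j=0$ for all edges $ij$. Now use the isomorphism of [DS].
- **TSP.** The system $Ax=\mathbf1$ is equivalent to a CNF formula of length $O(N)$ in the same variables. The standard reduction from satisfiability produces a graph on $O(N)$ vertices whose Hamiltonian cycles project onto the satisfying assignments, with each variable read from one edge. This is the reduction used for the TSP polytope in [FMPTW]. Setting all non-edges to zero gives the required face.

Padding the instances gives the statement for every large $n$. ∎

## 6. Matching

The matching polytope has polynomial-size approximations for every fixed accuracy, so Corollary 10 with constant $q$ cannot give a linear bound. Instead we show that the single fiber from Proposition 9 already contains a hard instance.

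Let $H_N$ be the graph obtained from $K_N$ by replacing every edge with a path of three edges. It has $N^2$ vertices.

**Lemma 12.** Let $\delta=10^{-6}$, let $n$ be large, and put $s=\lfloor\delta n\rfloor$ and $N=\lfloor n^{1/20}\rfloor$. Suppose a family $\mathcal M$ consists of at least an $e^{-\delta s}$ fraction of the $s$-edge matchings of $K_n$. Then $K_n$ contains a copy $H$ of $H_N$ such that every matching of $H$ is contained in a member of $\mathcal M$.

*Proof.* Let $E=E(K_n)$, and let $\mathcal D$ be the family of all subsets of members of $\mathcal M$.

*Step 1: small random edge sets of a dense graph lie in $\mathcal D$.* We use the conditioning argument known from correlation rounding [RT]. Let $(e_1,\dots,e_s)$ be a uniformly random ordering of a uniformly random member of $\mathcal M$.

A uniform sequence in $E^s$ consists of disjoint edges with probability at least $(1-4\delta)^s\ge e^{-5\delta s}$. So the entropy of $(e_1,\dots,e_s)$ is at least $s\ln|E|-6\delta s$. Put
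$$d_j=\ln|E|-\mathsf H(e_{j+1}\mid e_1,\dots,e_j),\qquad0\le j<s,$$
where $\mathsf H$ denotes entropy. These numbers are nonnegative and sum to at most $6\delta s$. They are nondecreasing by exchangeability. Hence $d_j\le12\delta$ for $j\le s/2$.

Put $R=\lfloor n^{1/3}\rfloor$. By averaging, some $j$ with $j+R\le s/2$ has $d_{j+R}-d_j=O(R/n)$. Given $e_1,\dots,e_j$, let $\nu$ be the conditional law of $(e_{j+1},\dots,e_{j+R})$, and let $\omega$ be its common marginal. The chain rule gives
$$\mathbb E\,\mathrm{KL}(\omega\,\|\,\mathrm{unif})=d_j\le12\delta,$$
$$\mathbb E\,\mathrm{KL}(\nu\,\|\,\omega^{\otimes R})=\sum_{i<R}(d_{j+i}-d_j)=O(R^2/n).$$
By Markov's inequality, fix $e_1,\dots,e_j$ so that the first divergence is at most $36\delta$ and the second is $o(1)$. Pinsker's inequality now has two consequences.

- The graph $G=\{e:\omega(e)\ge1/(2|E|)\}$ misses at most a fraction $2\sqrt{18\delta}<1/100$ of $E$.
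- The set formed by $R$ independent samples from $\omega$ lies in $\mathcal D$ with probability $1-o(1)$.

Now take a Poisson number of samples, with mean $R/2$. This number is at most $R$ with probability $1-o(1)$. Each edge of $G$ appears independently, with probability at least $p:=R/(5|E|)$. Since $\mathcal D$ is closed under taking subsets, the $p$-random subset $G_p$ of $G$ satisfies
$$\Pr[G_p\in\mathcal D]=1-o(1).\tag{8}$$

*Step 2: a random copy of $H_N$.* Discard the vertices with more than $n/10$ non-neighbors in $G$. There are at most $n/10$ of them.

Embed $H_N$ in the remaining graph one vertex at a time, starting with its $N$ branch vertices. Choose each image uniformly among the unused vertices adjacent to the images of its previously embedded neighbors. There are at most two such neighbors, so there are always at least $0.7n-N^2\ge n/2$ choices.

The resulting copy $H$ contains a given vertex set $U$ with probability at most $(2N^2/n)^{|U|}$. Hence, for every matching $F$,
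$$\Pr[F\subseteq E(H)]\le(4N^4/n^2)^{|F|}.\tag{9}$$

*Step 3: second moment.* Suppose every copy $H$ has a matching $M_H\notin\mathcal D$. Define a function of $G_p$ by
$$Z=\mathbb E_H\big[p^{-|M_H|}\,\mathbf1[M_H\subseteq G_p]\big].$$
Then $\mathbb EZ=1$. For independent copies $H$ and $H'$, inequality (9) gives
$$\mathbb EZ^2=\mathbb E\,p^{-|M_H\cap M_{H'}|}\le\mathbb E_H\sum_{F\subseteq M_H}\Big(\frac{4N^4}{pn^2}\Big)^{|F|}\le\Big(1+\frac{4N^4}{pn^2}\Big)^{N^2}.$$
This is $1+o(1)$, because $N^6=o(R)$. Thus $\Pr[Z>0]\ge1/\mathbb EZ^2=1-o(1)$. But $Z>0$ implies $G_p\notin\mathcal D$, contradicting (8). ∎

### Proof of Theorem 4

Let $P_N$ denote the matching polytope of $K_N$. We use two known results.

- Edmonds [Ed]: $P_N$ is described by nonnegativity, the degree constraints, and the inequalities $y(E(U))\le(|U|-1)/2$ for odd vertex sets $U$.
- Sinha [Si]: there is an absolute constant $\gamma>0$ such that, for $2/N\le\eta\le1$, every polytope $K$ with $P_N\subseteq K\subseteq(1+\eta)P_N$ has $\operatorname{xc}(K)\ge\binom N{\lfloor\gamma/\eta\rfloor}$.

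Choose an integer $q=O(d^2)$ with $q\ge4$ and $\gamma\sqrt q/2\ge20d+1$. Let $\delta,s,N$ be as in Lemma 12. Suppose that $P_n$ has a linear formulation of size $m\le n^d$ with $(8q^2)^k\le e^{\delta s}$.

Apply Proposition 9 with $\mu$ uniform on the $s$-edge matchings, and then apply Lemma 12. We obtain a fiber $F_t\subseteq P_n$ and a copy $H$ of $H_N$ with the following property: for every matching $M$ of $H$, some $x\in F_t$ satisfies $x\ge(1-1/q)\mathbf1_M$.

For $y\in\mathbb R^{E(K_N)}$, define $\Phi(y)\in\mathbb R^{E(H)}$ by giving the three edges that replace $e$ the values $y_e,\ 1-y_e,\ y_e$. Let $K$ be the set of all $y\ge0$ that satisfy the degree constraints of $K_N$ and for which
$$x|_{E(H)}\ge(1-1/q)\,\Phi(y)\quad\text{for some }x\in F_t.$$
Then $K$ is a polytope with $\operatorname{xc}(K)\le m+O(N^2)$. Since $\Phi$ maps matchings to matchings, $P_N\subseteq K$.

Let $y\in K$, and let $U\subseteq[N]$ have odd size $u\ge3$. The degree constraints give $y(E(U))\le u/2$. The set $U$, together with the subdivision vertices of its edges, has odd size $u^2$. The corresponding odd-set inequality is valid for $F_t$, so
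$$\Big(1-\frac1q\Big)\Big(\binom u2+y(E(U))\Big)\le\frac{u^2-1}2=\binom u2+\frac{u-1}2.$$
Since $\binom u2+y(E(U))\le u^2/2$, we obtain
$$y(E(U))-\frac{u-1}2\le\min\Big\{\frac12,\frac{u^2}{2q}\Big\}\le\frac u{2\sqrt q}\le\frac2{\sqrt q}\cdot\frac{u-1}2.$$
By Edmonds' theorem, $K\subseteq(1+2/\sqrt q)P_N$. Sinha's theorem then gives
$$n^d+O(N^2)\ge\operatorname{xc}(K)=\Omega_d(N^{20d+1})=\Omega_d(n^{d+1/20}).$$
This is false for large $n$. Hence $k>\delta s/\ln(8q^2)=\Omega(n/\log(d+1))$. ∎

## 7. What remains open

For the TSP polytope, the number of integer variables needed at polynomial size lies between $\Omega(n)$ and $O(n\log n)$, and we do not determine it. For matching, the constant in Theorem 4 decreases with the exponent $d$, and we do not obtain $\Omega(n)$ for formulations of exponential size. We also do not know the true order of the error term in Theorem 1.
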